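\documentclass[11pt]{article}
\usepackage{fullpage,times,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\OPT}{\mathtt{OPT}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\tO}{\tilde O}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}
\title{Constant-Time Rank and Select without Order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Given a set $S\subseteq[U]$ of $n$ keys, the \emph{two-sided perfect hashing} problem asks to store a permutation $\pi$ of $[U]$, chosen by the data structure, that maps $S$ onto $\{0,\ldots,n-1\}$. If $\pi$ must preserve the order of the keys and of the non-keys, evaluating $\pi$ and $\pi^{-1}$ is the rank and select problem, for which constant time costs $U/\poly\lg U$ redundant bits. Yu showed that without the order, polylogarithmic redundancy suffices to evaluate $\pi$ in \emph{expected} constant time. His dictionary was later made worst-case, but the hash function was not.

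We give a deterministic cell-probe data structure that, for all $n$ and $U$, uses
\[\lg\tbinom Un+O(\lg U)\]
bits and evaluates both $\pi$ and $\pi^{-1}$ with $O(1)$ probes in the \emph{worst case}. On a word RAM, with all tables counted, we obtain constant time with redundancy $O(U^{1-\delta})$. The main ingredient is a way to sample a nearly uniform string of any prescribed Hamming weight so that each output bit makes $O(1)$ adaptive cell probes.
\end{abstract}

\section{Introduction}
Let $S\subseteq[U]=\{0,\ldots,U-1\}$ be a set of $n$ keys. A \emph{two-sided perfect hash function} for $S$ is a permutation $\pi$ of $[U]$ with $\pi(S)=[n]$. It numbers the keys consecutively, and then the non-keys. A data structure may pick any such $\pi$, and has to support
\begin{itemize}
\item $\mathtt{hash}(x)$: return $\pi(x)$;
\item $\mathtt{unhash}(y)$: return $\pi^{-1}(y)$.
\end{itemize}
Since $x\in S$ exactly when $\pi(x)<n$, this takes at least $\OPT:=\lg\binom Un$ bits. The excess is called the \emph{redundancy}.

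The standard choice of $\pi$ preserves the order within $S$ and within its complement. The two queries are then \emph{rank} and \emph{select}, the basic operations of succinct data structures. P\v{a}tra\c{s}cu~\cite{Pat08} supports them in constant time with redundancy $U/\lg^cU$, for any constant $c$. This cannot be improved: P\v{a}tra\c{s}cu and Viola~\cite{PV10} proved that rank on $U$-bit vectors, with $t$ probes to $w$-bit cells, needs $U+U/w^{O(t)}$ bits.

Many uses of rank and select need only \emph{some} consecutive numbering, for example to index an array of values or to descend a wavelet tree. Yu~\cite{Yu20} introduced two-sided perfect hashing for this purpose. His main theorem supports $\mathtt{hash}$ with redundancy $\poly\lg n+O(\lg\lg U)$, in expected constant time, and his dictionary and arithmetic codes are derived from it. The randomization is built into that design: a small fraction of the queries take polylogarithmic time. Hu, Liang, Yu, Zhang and Zhou~\cite{HLYZZ25} later obtained a dictionary with worst-case constant time, by a method that avoids numbering the keys. To our knowledge, for dense sets, every worst-case constant-time solution to the hashing problem still had redundancy $U/\poly\lg U$. It was thus unclear whether the lower bound for rank comes from the order, or from the numbering itself.

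\subsection{Our contributions}
We show that it comes entirely from the order.

\begin{theorem}[main theorem]\label{thm:main}
For all $0\le n\le U$, there is a deterministic data structure in the cell-probe model with word-size $\lceil\lg U\rceil$ that stores any $S\subseteq[U]$ of size $n$ in
\[\OPT+O(\lg U)\]
bits, defines a permutation $\pi$ of $[U]$ with $\pi(S)=[n]$, and answers $\mathtt{hash}$ and $\mathtt{unhash}$ with $O(1)$ probes in the worst case.
\end{theorem}

No shared randomness is used. Compared with~\cite{Yu20}, the time bound is worst-case, the inverse is supported, and the redundancy is a constant number of words. On the other hand, the query algorithm is non-uniform, and we give no efficient preprocessing algorithm.

\paragraph{Word RAM.} The non-uniformity can be stored in memory, at a cost that is still polynomially below the lower bound for rank.

\begin{corollary}\label{cor:ram}
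There is a constant $\delta>0$ such that $\mathtt{hash}$ and $\mathtt{unhash}$ can be supported in worst-case constant time on a word RAM using $\OPT+O(U^{1-\delta})$ bits, including all lookup tables.
\end{corollary}

\paragraph{Dictionaries and arithmetic codes.} Both applications in~\cite{Yu20} now hold in the worst case.

\begin{corollary}\label{cor:apps}
In the cell-probe model:
\begin{enumerate}
\item[(a)] A set of $n$ keys from $[U]$ with values from $\Sigma$, $|\Sigma|\le\poly\,U$, can be stored in $\OPT+n\lg|\Sigma|+O(\lg U)$ bits, so that looking up a key, overwriting its value, and retrieving the $i$-th pair in some fixed order each take $O(1)$ probes.
\item[(b)] A string in $\Sigma^n$ with symbol frequencies $f_a$ can be stored in $\lg(n!/\prod_af_a!)+O(|\Sigma|\lg n)$ bits, so that reading a symbol, or locating the $i$-th occurrence of a symbol in some fixed order, takes $O(\lg|\Sigma|)$ probes.
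\end{enumerate}
\end{corollary}

\paragraph{Sampling.} The hard part of Theorem~\ref{thm:main} is to make the number of ones in a random string exactly $n$ when nobody can count them.

\begin{theorem}\label{thm:sample}
For every constant $c$ and all $0\le n\le U$, there is a map from independent uniform cells of $O(\lg U)$ bits to $\{0,1\}^U$ such that each output bit makes $O(1)$ adaptive probes, and the output is within statistical distance $O(\lg^{-c}U)$ of the uniform distribution on strings of weight $n$.
\end{theorem}

\subsection{Related work}
Constant-time perfect hashing is due to Fredman, Koml\'os and Szemer\'edi~\cite{FKS84}. Pagh~\cite{Pagh01} and Raman, Raman and Rao~\cite{RRR07} gave dictionaries with redundancy $o(n)+O(\lg\lg U)$, the latter with rank and select on the keys. For $U\le\poly\,n$, the dictionary of~\cite{HLYZZ25} has redundancy $\poly\lg n$ in the cell-probe model and $n^\epsilon$ on the RAM. Golynski~\cite{Gol09} proved that a \emph{given} permutation and its inverse cannot both be evaluated quickly with small redundancy. His bound does not apply here, as only $S$ is given.

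Viola~\cite{Vio12} connected succinct data structures to sampling. Strings of fixed weight are a standard hard distribution for samplers that probe \emph{bits}~\cite{Vio12,FLRS23,KOW24}. For cell probes, Alekseev, G\"o\"os, Myasnikov, Riazanov and Sokolov~\cite{AGMRS25} showed that a uniform permutation needs $(\lg U)^{1/2-o(1)}$ probes. Our sampler shows that $O(1)$ probes suffice for a permutation under which the preimage of one fixed set is nearly uniform.

\subsection{Technical contributions}
Our main contribution is a decomposition of the multivariate hypergeometric distribution into \emph{independent} moves, each of which conserves the total and can be inspected locally (Lemma~\ref{lem:main}). The proof passes through measures with negative coefficients. Signed compound Poisson approximations are classical, see~\cite{BC02}. What we add is a telescoping factorization over a tree whose factors are, up to negligible error, probability distributions.

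The other tools build on earlier ideas. Using the unneeded choices of an encoder to carry data is bits-back coding~\cite{HC93}, and is the purpose of data interpretation in~\cite{Yu20}. Evaluating a dense linear map locally, with the help of an array stored alongside it, comes from augmented retrieval~\cite{HLYZZ25,HKLYZZ25}. Lemma~\ref{lem:recycle} combines the two. Lemma~\ref{lem:throw} resembles the analysis of unbalanced Feistel networks~\cite{MRS09}.

\section{Overview}
\subsection{From storing to sampling}
Suppose that random cells define a permutation $\pi$ that can be evaluated in both directions with $O(1)$ probes, and that $\pi^{-1}([n])$ is nearly uniform. To store a typical $S$, we could store cell contents that produce it. This is wasteful, because many contents produce $S$. We use this freedom to make a hash of some of the cells equal to the contents of other cells, which then need not be stored. All but $O(\lg U)$ bits of the waste are recovered. A permutation of the universe, taken from a short fixed list, makes every $S$ typical.

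\subsection{Sums that nobody computes}
Cut the universe into blocks with polylogarithmically many expected keys. The difficulty is to generate the numbers of keys in the blocks, which must sum to $n$. If we split $n$ recursively along a binary tree, the count of a block depends on $\lg n$ cells.

However, no query needs to know that count. Suppose it is a sum of polylogarithmically many contributions. We give each contribution its own \emph{slots} in the block, and place the slots at random positions. A query finds out which slot it is in, and evaluates only that contribution. The keys of the block are still a uniform subset of the right size.

This is enough to generate multinomial counts. A node with $M$ balls gives a fixed number of them to each child. Only about $\sqrt M$ balls remain, and it throws these directly into blocks. There are few enough of them that a block can find the ones it receives.

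\subsection{Negative probabilities}
Our counts are conditioned binomials, whereas multinomial counts are conditioned Poissons. The difference matters: unlike a ball, a new key must avoid the existing keys, so the levels of the tree are not independent. Nor can we fix this by using balls of several sizes, since the fourth cumulant of a binomial with success probability $1/2$ is negative.

We therefore allow a \emph{negative} expected number of balls of some sizes. A ball of this kind removes $k$ keys from one block, and to conserve the total it throws $k$ new keys into the whole universe. We write the resulting generating function as a telescoping product, in which the factor of a tree node widens the range of these throws from a child to the node. Such a factor has negative coefficients. But it depends on only four averages, and after it is multiplied by the ordinary binomial split at the node, its negative coefficients become negligible. It is then a distribution on four numbers, which one cell can sample.

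\subsection{Organization}
Section~\ref{sec:prelim} fixes notation, and Section~\ref{sec:tools} develops four tools. Section~\ref{sec:red} derives the corollaries. Section~\ref{sec:ds} proves Theorems~\ref{thm:main} and~\ref{thm:sample} from the main technical lemma, which is proved in Section~\ref{sec:proof}.

\section{Preliminaries and Notations}\label{sec:prelim}
Let $w=\lceil\lg U\rceil$. We assume that $U$ exceeds a large constant. In the cell-probe model only memory accesses are counted, and the query algorithm may depend arbitrarily on $U$ and $n$. We freely use cells of $O(w)$ bits.

A quantity is \emph{negligible} if it is at most $U^{-C}$, where the constant $C$ can be made as large as we like by changing other constant factors, such as the length of a cell. Negligible errors will only be amplified by a fixed polynomial in $U$. A \emph{random cell} is a uniform string of $O(w)$ bits. It can sample any distribution on $2^{O(w)}$ outcomes with negligible error, without leaving its support.

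We use a large constant $\gamma$. The notation $\tO(\cdot)$ hides a factor $w^{O(1)}$ whose exponent does not depend on $\gamma$.

We identify a signed measure on $\Z^d$ with its generating series, so that convolution is multiplication. Let $\|F\|$ be the sum of the absolute values of the coefficients. Then $\|FG\|\le\|F\|\|G\|$ and $\|\exp F\|\le e^{\|F\|}$. Substituting series of norm at most one into a power series does not increase its norm. We write $F\approx G$ if $\|F-G\|$ is negligible.

We need the spillover representation of~\cite{Pat08} in the following form.

\begin{proposition}[{\cite[Section 4]{Yu20}}]\label{prop:spill}
For a parameter $\kappa=O(w)$, there is a notion of strings with real lengths such that:
\begin{enumerate}
\item an element of $[R]$, $R\le2^\kappa$, is a string of length $\lg R$, and a string of length $s$ fits in $\lceil s\rceil$ bits;
\item strings of prescribed lengths $s_1,\ldots,s_B$ can be concatenated into one string of length at most $\sum_is_i+16B2^{-\kappa}$;
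\item a pair consisting of $i\in\{1,\ldots,B\}$ and a string of prescribed length $s_i$ can be fused into one string of length at most $\lg\sum_i2^{s_i}+4B2^{-\kappa}$.
\end{enumerate}
An access to a component, or recovering the fused index, takes $O(1)$ accesses to the combined string.
\end{proposition}

\section{Local Codes and Samplers}\label{sec:tools}
\subsection{Small sets}
By \emph{rank and select} on a set we mean testing a position, finding its rank among the members or among the non-members, and inverting these two maps. Yu~\cite{Yu20} gives a rank structure for all small sets. We also need select, but only for typical sets.

\begin{lemma}\label{lem:small}
Let $V\le U$ and $m\le w^c$ for a constant $c$. All but a negligible fraction of the $m$-subsets of $[V]$ can be declared \emph{regular}, so that the following holds.
\begin{enumerate}
\item[(a)] A list of at most $U$ regular sets with prescribed parameters $(V_i,m_i)$ can be stored in $\sum_i\lg\binom{V_i}{m_i}+2$ bits, supporting rank and select on each with $O(1)$ probes.
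\item[(b)] Random cells can define a set negligibly close to uniform, supporting the same queries with $O(1)$ probes.
\end{enumerate}
\end{lemma}
\begin{proof}
We describe a set in $O(1)$ rounds. Let $B=\lceil\sqrt w\rceil$, and choose a constant $d$ with $B^d\ge4m$. In each of $d$ rounds, split every current interval into $B$ nearly equal parts, and record the number of keys in each. Such a step has $2^{o(w)}$ outcomes. Afterwards, every interval either has length at most one, or contains at most $1/2$ key of a random set in expectation. So it has $t=Cw$ or more keys with probability at most $2^{-t}$.

In the next round, for each interval, repeatedly halve every part that has at least two keys. Record the final parts and which of them hold a key. Given the earlier halvings, each halving leaves keys on both sides with probability at least $1/2$, and fewer than $t$ halvings can do so. Hence no interval needs more than $10t$ halvings, except with negligible probability. Call the set regular in this case. This step then has $2^{O(w)}$ outcomes. In the last round, record the position of each key within its part.

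Given the outcome of a step, the contents of its parts range over a product set. For (a), encode the parts, concatenate, and fuse the outcome, using Proposition~\ref{prop:spill} with $\kappa$ a large multiple of $w$. By induction, the length is at most the logarithm of the number of sets encoded, plus a negligible amount. Finally, concatenate the whole list. For (b), let each step draw its outcome from its own random cell.

Each outcome gives the numbers of keys and non-keys in all its parts. A query can therefore descend by position, by rank among the keys, or by rank among the non-keys.
\end{proof}

\subsection{Small permutations}
\begin{lemma}\label{lem:perm}
Let $B=\lceil w^{1/4}\rceil$ and $L=B^d$ for a constant $d$. Then $O(L)$ random cells define a permutation of $[L]$ that is negligibly close to uniform and can be evaluated in both directions with $O(1)$ probes.
\end{lemma}
\begin{proof}
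Draw the leading base-$B$ digits of the $L$ values. They form a uniform string in which every digit occurs $B^{d-1}$ times. Generate it along a $B$-ary tree of depth $d$ over the positions: given the histogram of a node, its cell draws the histograms of its children, among $2^{o(w)}$ outcomes. One descent finds the digit at a position and its rank among equal digits, or the position with a given digit and rank. For each digit, map these ranks to the remaining $d-1$ digits by an independent, recursively generated permutation.
\end{proof}

\subsection{Throwing balls}
\begin{lemma}\label{lem:throw}
Let $1\le N\le U$ and $R=\lfloor N^{1/4}\rfloor$. Consider $N$ blocks with $O(w)$ \emph{seats} each. Then $O(N)$ random cells define an injection from $R^2$ balls to the seats, such that the blocks of the balls are negligibly close to independent and uniform. The seat of a ball, and the ball in a seat (if any), can be found with $O(1)$ probes.
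\end{lemma}
\begin{proof}
Partition the blocks into \emph{fine} intervals of between $R$ and $2R$ blocks. Group these into \emph{coarse} intervals of between $R$ and $2R$ fine intervals. Ball $(i,j)\in[R]^2$ is placed in three steps.
\begin{enumerate}
\item Its own cell picks a coarse interval $X$ with probability $|X|/N$.
\item A function $\phi_{X,j}$ maps $[R]$ to the fine intervals of $X$. Let $Y=\phi_{X,j}(i)$, and let $r$ be the rank of $i$ in $\phi_{X,j}^{-1}(Y)$.
\item A function $\psi_Y$ maps $[R]\times[Cw]$ to $Y$. The ball goes to block $b=\psi_Y(j,r)$, and its seat is the rank of $(j,r)$ in $\psi_Y^{-1}(b)$.
\end{enumerate}
Given a seat, one undoes steps 3 and 2 and checks step 1.

Ideally, the functions have independent values, with $\phi_{X,j}$ choosing intervals in proportion to their lengths and $\psi_Y$ choosing uniformly. Except with negligible probability, all preimages have size at most $Cw$ under $\phi_{X,j}$ and at most $6Cw$ under $\psi_Y$. We condition the functions on this. Distinct balls in $Y$ have distinct pairs $(j,r)$, so the ideal blocks are independent and uniform, up to negligible error.

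It remains to fit each function in one cell. The number of balls that use a given function is a sum of independent indicators with mean at most $4/R$. For $t=\lceil Cw/\lg(Rw)\rceil$, it reaches $t$ with probability at most
\[(4e/Rt)^t\le(Rw)^{-t/2}\le2^{-Cw/2}.\]
So only the joint distributions of $t$ values matter. There are $(Rw)^{O(t)}=2^{O(w)}$ ways to specify $t$ arguments and their values. By Hoeffding's inequality, there is a fixed list of $2^{O(w)}$ samples from the conditioned distribution on which all these joint distributions are correct up to negligible error. Let the cell pick a function from this list. Applying this first to step 2, and then to step 3 given step 2, proves the lemma.
\end{proof}

\subsection{Recycling}
\begin{lemma}\label{lem:recycle}
Let $\Omega=\{0,1\}^{O(w)}$ and $m\le\poly\,U$, and let $\F$ be a binary field with $2m|\Omega|\le|\F|\le2^{O(w)}$. There is $g=\tO(m)$ such that the following holds for all $r\le m$ and $\ell\ge g+r$. Every tuple $\phi$ of functions $\phi_1,\ldots,\phi_m:\Omega\to\F$ defines a decoder from memories of
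\[m\lg|\Omega|+(\ell-r)\lg|\F|\]
bits to pairs $(z,a)\in\Omega^m\times\F^\ell$, which reads any entry with $O(1)$ probes. If $X$ is a set of at least $|\F|^r$ pairs with distinct first components, and $\phi$ is uniformly random, then with probability at least $1/3$ some memory decodes to a member of $X$.
\end{lemma}
\begin{proof}
Take distinct $\omega_1,\ldots,\omega_m\in\F$, and let $H=(\omega_j^i)_{i\in[r],j}$. Any $r$ columns of $H$ are independent. The entries of $Hu$ are the first $r$ coefficients of $\sum_ju_j/(1-\omega_jt)$. Adding these fractions in a balanced tree with fast polynomial multiplication~\cite{CK91} gives a circuit for $H$ with $g=\tO(m)$ gates, each a linear combination of two earlier values.

The memory holds $z$, one field element $u_j$ for each gate, and the last $\ell-g-r$ entries of $a$. The inputs of the circuit are $\phi(z)=(\phi_j(z_j))_j$. For $j\le g$, the decoder defines $a_j$ as $u_j$ minus the combination that gate $j$ would compute from the stored values of its two predecessors. The next $r$ entries of $a$ are the stored values of the output gates.

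Given $z$, there is exactly one choice of $u$ that gives any desired $a_1,\ldots,a_g$. The output gates then hold $H\phi(z)$ plus a fixed linear function of $a_1,\ldots,a_g$. So $(z,a)$ is the decoding of some memory if and only if $H\phi(z)=\tau(a)$, for a map $\tau$ that does not depend on $\phi$.

Let $Z$ count the members of $X$ satisfying this equation. Then $\E Z=|X|/|\F|^r\ge1$. If $z'$ differs from $z$ in $d$ entries, then given $\phi(z)$, the vector $H\phi(z')$ is uniform on an affine subspace of dimension $\min(d,r)$. There are at most $(m|\Omega|)^d$ such $z'$. Hence
\[\E Z^2\le\E Z\cdot\Big(1+\sum_{d\ge1}2^{-d}+\E Z\Big),\]
and $\Pr[Z>0]\ge(\E Z)^2/\E Z^2\ge1/3$.
\end{proof}

\section{Reductions to Perfect Hashing}\label{sec:red}
\paragraph{Proof of Corollary~\ref{cor:ram}.} Cut $[U]$ into chunks of size $U'=\lceil U^\epsilon\rceil$, with a possibly shorter last chunk, and apply Theorem~\ref{thm:main} to each. For every chunk, store its number of keys, its address, and the numbers of keys and non-keys before it. The chunk structures take $\OPT+O(U^{1-\epsilon}\lg U)$ bits in total. Their query algorithms are decision trees of constant depth over $O(\lg U')$-bit cells. All these trees, for all counts and all queries, fit in $(U')^{O(1)}\le\sqrt U$ bits when $\epsilon$ is small.

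A $\mathtt{hash}$ query adds an offset to the answer of its chunk. An $\mathtt{unhash}$ query must first locate its argument among $O(U^{1-\epsilon})$ intervals of labels. A trie of fan-out $U^{\epsilon/2}$ on their endpoints does this in constant time with $O(U^{1-\epsilon/2})$ words.\qed

\paragraph{Proof of Corollary~\ref{cor:apps}.} These are the reductions of~\cite{Yu20}. For (a), put the value of $x$ at index $\pi(x)$ of an array. By~\cite{DPT10}, the array takes $\lceil n\lg|\Sigma|\rceil$ bits and can be read and written with $O(1)$ probes.

For (b), split $\Sigma$ into two halves, and apply Theorem~\ref{thm:main} to the positions whose symbols lie in the first half. Permute the string by $\pi$ and recurse on its two parts, storing a count and pointers at each node. The binomial coefficients multiply to the multinomial coefficient. Reading a symbol descends with $\mathtt{hash}$, and locating an occurrence ascends with $\mathtt{unhash}$.\qed

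\section{The Data Structure}\label{sec:ds}
Consider $N\ge1$ blocks of $V$ positions each, with $NV\le U$, containing $T$ keys in total. Call $(N,V,T)$ \emph{admissible} if
\[w^{2\gamma}/2\le T/N\le2w^{2\gamma}\qquad\text{and}\qquad T\le0.6\,NV.\]
Put $\mu=T/N$, $\rho=\mu/V$ and $\sigma^2=V\rho(1-\rho)$. Then $\sigma=\Theta(w^\gamma)$ and $\mu=\Theta(\sigma^2)$.

Fix a binary tree with the blocks as leaves. A node $v$ above $N_v\ge2$ blocks has children above $\lfloor N_v/2\rfloor$ and $\lceil N_v/2\rceil$ blocks, so the depth is at most $w$. To \emph{throw a ball of value $\kappa$ into $v$} is to add $\kappa$ to an independent, uniformly random block below $v$.

\begin{definition}[move]
A \emph{move} at an internal node $v$ has at most four groups. Group $g$ has a fixed child of $v$, a fixed integer value $\kappa_g$ with $1\le|\kappa_g|\le\sigma$, and a random count $M_g\ge0$ with $|\kappa_g|M_g=O(w\sigma\sqrt{N_v})$. The counts may have any joint distribution under which $\sum_g\kappa_gM_g$ is constant. The \emph{effect} of the move is the vector in $\Z^N$ obtained by throwing, for each $g$, $M_g$ balls of value $\kappa_g$ into its child.
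\end{definition}

\begin{lemma}[main technical lemma]\label{lem:main}
Let $(N,V,T)$ be admissible. There are a fixed vector $t\in\Z^N$ and independent moves, $O(w^2)$ at each node, such that $t$ plus their effects is within statistical distance $\tO(\sigma^{-1/4})$ of the vector of block counts of a uniformly random $T$-subset of $[NV]$.
\end{lemma}

We defer its proof to Section~\ref{sec:proof}.

\subsection{From moves to a permutation}\label{sec:labels}
\paragraph{Slots.} Each move draws its counts from one random cell. For each group, divide the largest possible set of balls into batches, and apply Lemma~\ref{lem:throw} independently to each batch, over the blocks of the group's child. Only the first $M_g$ balls are \emph{active}. A batch holds $\Omega(\sqrt{N_v})$ balls, so a group has $O(w\sigma/|\kappa_g|)$ batches. Replace each seat by $|\kappa_g|$ \emph{slots}. Their \emph{default bit} is $0$ if $\kappa_g>0$, and $1$ if $\kappa_g<0$. An active ball flips the bits of the slots of its seat.

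Let $\Delta=\sum_g\kappa_gM_g$, which is a constant. Spread $|\Delta|$ further slots evenly over the blocks below $v$. They are always flipped, and their default bit is $1$ if $\Delta>0$ and $0$ otherwise. Now the move flips as many zeros as ones.

A block lies below $O(w^3)$ moves, and receives $O(w^2\sigma)$ slots from each. Add idle slots with bit $0$ so that all blocks have the same number $L=\tO(\sigma)$ of slots, a power of $\lceil w^{1/4}\rceil$.

\paragraph{Pairing the flips.} In each move, list the flipped zeros in the order of group, ball and slot within the seat, with the always-flipped slots last. List the flipped ones in the same way, and pair the two lists term by term. This defines an involution $\iota$ on the slots, which fixes the unflipped ones.

It can be evaluated with $O(1)$ probes. Given a slot, find the ball in its seat by Lemma~\ref{lem:throw}, and read the counts of the move. They tell whether the ball is active, the index of the slot in its list, and the partner ball. Then find the seat of the partner.

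\paragraph{Places and labels.} The number of slots of block $b$ that end with bit $1$ is a constant plus the total effect of the moves on $b$. So there is a constant $f_b$ such that adding $f_b$ to this number gives $t_b$ plus the effects. The true count of $b$ has variance at most $\sigma^2$, and the effects on $b$ total at most $L$ in absolute value. Lemma~\ref{lem:main} therefore implies $f_b=\mu\pm\tO(\sigma)$. In particular, $f_b$ and $V-L-f_b$ are both $\Omega(\sigma^2)$.

Block $b$ has $V$ \emph{places}: its $L$ slots, $f_b$ base places with default bit $1$, and $V-L-f_b$ base places with default bit $0$. Let $\iota$ fix the base places. The flips conserve the number of ones, and by Lemma~\ref{lem:main} this number is $T$. So we can fix a labelling of all places by $[NV]$ in which those with default bit $1$ receive the labels in $[T]$.

\paragraph{The permutation.} For every block $b$, choose independently
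\begin{itemize}
\item a uniform $L$-subset $P_b$ of $[V]$;
\item a permutation $\tau_b$ of $[L]$, by Lemma~\ref{lem:perm};
\item a uniform $f_b$-subset $B_b$ of $[V-L]$.
\end{itemize}
The $i$-th position of $P_b$ is assigned slot $\tau_b(i)$. The $i$-th position outside $P_b$ is assigned a base place, with default bit $1$ if $i\in B_b$ and $0$ otherwise, according to the rank of $i$ in $B_b$ or its complement. Define
\[\pi(x)=\mathrm{label}\big(\iota(\mathrm{place}(x))\big).\]
Both $\pi$ and $\pi^{-1}$ take $O(1)$ probes to the random cells and $O(1)$ rank and select queries on $P_b$ and $B_b$. There are $N\cdot\tO(\sigma)$ random cells in total.

We have $\pi(x)<T$ exactly when the place of $x$ ends with bit $1$. Fix the moves and their throws, and suppose the $\tau_b$ are exactly uniform. Then the set of such $x$ in a block has a fixed size, its distribution is invariant under all permutations of the block, and different blocks are independent. By Lemma~\ref{lem:main},
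\begin{equation}\label{eq:close}
\pi^{-1}([T])\text{ is within distance }\tO(\sigma^{-1/4})\text{ of a uniform $T$-subset of }[NV].
\end{equation}

\subsection{Sets of any size}
By complementing $S$ and reversing the labels, we may assume $1\le n\le U/2$. Let $V=\lceil w^{2\gamma}U/n\rceil$ and $N=\lfloor U/V\rfloor$. The last $U-NV$ positions form a \emph{leftover} block, and a random set has at most $w^{2\gamma}+1$ keys there in expectation. Their number $n_0$ is within $w^{\gamma+1}$ of its mean except with negligible probability. For each such $n_0$, either $N=0$, or $(N,V,n-n_0)$ is admissible.

\begin{proof}[Proof of Theorem~\ref{thm:sample}]
Draw $n_0$ from one cell. Generate the leftover block and all sets $P_b,B_b$ by Lemma~\ref{lem:small}(b), and run the construction above with $T=n-n_0$. Apply~\eqref{eq:close}, with $\gamma$ large in terms of $c$.
\end{proof}

\subsection{Final data structure}
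\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix a value $n_0$ in the above range whose probability is $\Omega(1/U)$, and put $T=n-n_0$. We first store a set with $n_0$ keys in the leftover block, assuming they form a regular set. Lemma~\ref{lem:small}(a) stores these keys in $\lg\binom{U-NV}{n_0}+2$ bits, and we give the leftover positions the last labels among the keys and among the non-keys. If $N=0$, nothing else is stored. Otherwise, let $S'$ be the remaining $T$ keys.

\paragraph{Many ways to produce a set.} An \emph{outcome} of Section~\ref{sec:labels} consists of the random cells and all sets $P_b$ and $B_b$. Let $K$ be the number of outcomes, which are equally likely. All but a negligible fraction have only regular sets. By~\eqref{eq:close}, at least half of the $T$-subsets $S'$ are produced by at least
\[\xi:=K\Big/\Big(2\tbinom{NV}T\Big)\]
outcomes with only regular sets. Call these $S'$ \emph{good}.

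\paragraph{Space usage.} Encode an outcome as a pair $(z,a)$. The string $z\in\Omega^m$ consists of the random cells and the code of the sets $P_b$ from Lemma~\ref{lem:small}(a). The string $a\in\F^\ell$ is the code of the sets $B_b$. Both are padded to whole cells, so
\[m\lg|\Omega|+\ell\lg|\F|\le\lg K+O(w).\]
We have $m=N\cdot\tO(\sigma)$. Since $\lg\binom{V-L}{f_b}=\Omega(\sigma^2)$, we also have $\ell=\Omega(N\sigma^2/w)$. For large $\gamma$, the hypothesis $\ell\ge g+r$ of Lemma~\ref{lem:recycle} thus holds for all $r\le m$.

Fix a good $S'$, and let $X$ consist of the encodings of the outcomes that produce it. Since $S'$ and the sets $P_b$ determine the sets $B_b$, the members of $X$ have distinct first components. Let $r=\max\{0,\lfloor\log_{|\F|}\xi\rfloor\}$. Then $|\F|^r\le|X|\le|\Omega|^m$, so $r\le m$. By Lemma~\ref{lem:recycle}, with probability at least $1/3$ over $\phi$, some member of $X$ is represented by a memory of
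\[\lg K-\lg\xi+O(w)=\lg\tbinom{NV}T+O(w)\]
bits. With the leftover block, the total is at most $\OPT+O(w)$. The queries of Section~\ref{sec:labels} run through the decoder and take $O(1)$ probes.

\paragraph{Worst-case input.} Given any $S$, apply a uniformly random permutation to the universe and choose $\phi$ at random. With probability $\Omega(1/U)$, the leftover block has $n_0$ keys forming a regular set, $S'$ is good, and $\phi$ succeeds. There are at most $2^U$ sets, so some fixed list of $O(U^2)$ choices contains a successful one for every $S$. The list is hardwired into the query algorithm, and the data structure begins with the $O(w)$-bit index of a successful choice.
\end{proof}

\section{Decomposing the Block Counts}\label{sec:proof}
In this section we prove Lemma~\ref{lem:main}. A distribution on $\Z^N$ is a series in variables $x_b$, one for each block. A ball of value $\kappa$ thrown into $v$ is the series $N_v^{-1}\sum_{b\in v}x_b^\kappa$.

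\subsection{A criterion for positivity}
\begin{lemma}\label{lem:pos}
Let $d\le3$, and let $X_1,\ldots,X_d$ be independent, each either Poisson or binomial with success probability in $[1/3,2/3]$. Suppose their standard deviations satisfy $w^4\le s_i\le\poly\,U$. Let $R$ be their joint generating function, and write $|\zeta|_s^2=\sum_is_i^2|\zeta_i|^2$. Suppose a real polynomial $E$ and a vector $\lambda\in\mathbb R^d$ satisfy
\begin{equation}\label{eq:pert}
|E(e^{\zeta_1},\ldots,e^{\zeta_d})-\langle\lambda,\zeta\rangle|\le w^{-3}|\zeta|_s^2
\quad\text{whenever }|\mathrm{Re}\,\zeta|_s\le w,\ \mathrm{Im}\,\zeta\in[-\pi,\pi]^d.
\end{equation}
Let $\nu=R\exp(E)$, $\bar x=\E X+\lambda$ and $\Delta(x)^2=\sum_i(x_i-\bar x_i)^2/s_i^2$. Then $\nu$ has total mass $1$ and mean $\bar x$. Moreover, $\nu(x)>0$ whenever $\Delta(x)\le w$, and
\[\sum_{x:\Delta(x)>w}\Delta(x)|\nu(x)|\le2^{-\Omega(w^2)}.\]
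\end{lemma}
\begin{proof}
The mass and the mean follow from~\eqref{eq:pert} near $\zeta=0$. For every real $\eta$,
\[\nu(x)=(2\pi)^{-d}\int_{[-\pi,\pi]^d}R(e^\zeta)\,e^{E(e^\zeta)-\langle x,\zeta\rangle}\,d\theta,\qquad\zeta=\eta+i\theta.\]
We use two estimates for $|\eta|_s\le w$. First, if $|\zeta|_s\le2w$, Taylor expansion gives
\[\ln R(e^\zeta)=\langle\E X,\zeta\rangle+\tfrac12\sum_js_j^2\zeta_j^2+O(1/w),\]
because the cubic term is $O(|\zeta|_s^3/w^4)$. Second, $|R(e^\zeta)|\le R(e^\eta)\exp(-|\theta|_s^2/10)$ for all $\theta$. Indeed, tilting by $\eta$ leaves each coordinate Poisson or binomial with variance $v\ge s_j^2/2$, and its characteristic function has modulus at most $e^{-v(1-\cos\theta_j)}$.

Suppose $\Delta(x)\le w$. Choose $\eta_j=(x_j-\bar x_j)/s_j^2$, so that $|\eta|_s=\Delta(x)$. For $|\theta|_s\le w$, the integrand equals
\[(1+O(1/w))\exp\big(-\tfrac12|\eta|_s^2-\tfrac12|\theta|_s^2\big).\]
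For the other $\theta$, its modulus is at most $2\exp(-|\eta|_s^2/2-|\theta|_s^2/20)$. The first range dominates the integral, so $\nu(x)>0$.

Suppose $\Delta(x)>w$. Scale the same $\eta$ down to $|\eta|_s=w$. The integrand has modulus $O(\exp(w^2/2-w\Delta(x)))$, which is $O(e^{-w\Delta(x)/2})$. For $r\ge1$ there are $r^d2^{O(w)}$ lattice points with $\Delta\le r$, and summing gives the tail bound.
\end{proof}

\subsection{Throwing many balls}
\begin{lemma}\label{lem:dense}
Let $1\le|\kappa|\le\sigma$ and $\kappa^2M=O(\sigma^2N_v)$. The effect of throwing a fixed number $M$ of balls of value $\kappa$ into $v$ is negligibly close to a fixed vector plus the effects of independent moves, one at each internal node of the subtree of $v$.
\end{lemma}
\begin{proof}
If $v$ is a leaf or $M=0$, the effect is fixed. Otherwise, the number of balls entering a child is binomial, and is within $w\sqrt M$ of its mean except with negligible probability. Condition on this, and set aside for each child the smallest number of balls it can receive. The remaining balls form a move, because their number is constant and $|\kappa|w\sqrt M=O(w\sigma\sqrt{N_v})$. The numbers set aside are fixed and at most the means. So the ratio $M/N_v$ does not increase, and we can recurse.
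\end{proof}

\subsection{One jump size}
The next lemma is the heart of the proof. Its coefficient $c$ may be negative.

\begin{lemma}\label{lem:atom}
Let $1\le k\le\lceil\sqrt\sigma\rceil$ be an integer, let $c$ be a real number with $|c|k^2\le\sigma^{7/4}$, and let $m$ be an integer with $N\sigma^2/(4w)\le m\le N\sigma^2$. Put $Y=N^{-1}\sum_bx_b$. Then
\[Y^m\exp\Big(c\sum_b\big((Y/x_b)^k-1\big)\Big)\]
is negligibly close to the distribution of a fixed vector plus the effects of independent moves, $O(w)$ at each node.
\end{lemma}
\begin{proof}
Let $\delta=\sigma^{7/4}/k^2$. Then $\delta\ge\sigma^{3/4}/4$ and $|c|\le\delta$. At the root, put $c_v=c$ and $m_v=m$. For a child $u$ of $v$, put
\[c_u=c_v-\delta,\qquad m_u=\Big\lfloor\Big(1-\frac1{2w}\Big)\frac{N_u}{N_v}\,m_v\Big\rfloor.\]
Every node has $|c_v|=O(w\delta)$ and $\Omega(N_v\sigma^2/w)\le m_v\le N_v\sigma^2$. Define
\[Y_v=\frac1{N_v}\sum_{b\in v}x_b,\qquad A_v=\frac1{N_v}\sum_{b\in v}x_b^{-k},\qquad\Psi_v=c_vN_v(A_vY_v^k-1),\qquad F_v=Y_v^{m_v}\exp\Psi_v.\]
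At the root, $F_v$ is the series in the statement. At a leaf, $A_vY_v^k=1$, so $F_v$ is a monomial, whatever the value of $c_v$.

\paragraph{The factor of a node.} Let $v$ have children indexed by $0$ and $1$, and put $p_e=N_e/N_v\in[1/3,2/3]$. Then
\begin{equation}\label{eq:factor}
F_v=G(A_0,A_1,Y_0,Y_1)\,\exp(\Psi_0+\Psi_1),
\end{equation}
where, with $y=p_0y_0+p_1y_1$,
\[G(a_0,a_1,y_0,y_1)=y^{m_v}\exp\sum_{e=0,1}N_e\Big(c_v(a_ey^k-1)-(c_v-\delta)(a_ey_e^k-1)\Big).\]
This is a power series. Every monomial $a_0^{i_0}a_1^{i_1}y_0^{j_0}y_1^{j_1}$ in it satisfies
\begin{equation}\label{eq:conserve}
j_0+j_1-k(i_0+i_1)=m_v.
\end{equation}

\paragraph{The factor is almost positive.} By~\eqref{eq:conserve}, no information is lost by setting $y_1=1$. Then $G=R\exp(E)$, where
\[R=y^{m_v}\prod_e\exp\big(N_e\delta(a_e-1)\big),\qquad E=\sum_eN_ea_ef_e,\qquad f_e=c_v(y^k-1)-(c_v-\delta)(y_e^k-1).\]
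Here $R$ generates two Poisson variables with variances $s_e^2=N_e\delta$, and one binomial with variance $s_2^2=p_0p_1m_v$. Each $f_e$ is a polynomial in $y_0$ of degree at most $k$ and norm $O(w\delta)$, and it vanishes at $y_0=1$.

Write $a_e=e^{\zeta_e}$ and $y_0=e^{\zeta_2}$. When $|\mathrm{Re}\,\zeta|_s\le w$, the real parts of $\zeta_0$, $\zeta_1$ and $k\zeta_2$ are at most $1$ in absolute value. Use $a_ef_e=f_e+(a_e-1)f_e$, and let $\lambda_2\zeta_2$ be the linear part of $\sum_eN_ef_e$. We get
\[|E-\lambda_2\zeta_2|\le O(wN_v\delta)\Big(k\,(|\zeta_0|+|\zeta_1|)\,|\zeta_2|+k^2|\zeta_2|^2\Big).\]
Since $N_v\delta k^2/s_2^2=\tO(\sigma^{-1/4})$, the right side is $\tO(\sigma^{-1/8})|\zeta|_s^2$. For large $\gamma$, Lemma~\ref{lem:pos} applies with $\lambda=(0,0,\lambda_2)$. So $G$ is negligibly close to a probability distribution under which
\begin{equation}\label{eq:box}
|i_e-N_e\delta|\le w\sqrt{N_e\delta},\qquad j_0\text{ lies in an interval of length }O(w\sigma\sqrt{N_v}).
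\end{equation}

\paragraph{Passing balls to the children.} Let $G_{\rm low}$ consist of the monomials of $G$ with $j_0<m_0$ or $j_1<m_1$. The exponential in the definition of $G$ has no negative exponents, and its norm is $e^{O(wN_v\delta)}$. The Chernoff bound for the coefficients of $y^{m_v}$ therefore gives
\[\|G_{\rm low}\|\le\exp\big(-\Omega(m_v/w^2)+O(wN_v\delta)\big).\]
As $m_v=\Omega(N_v\sigma^2/w)$ and $\delta\le\sigma^{7/4}$, this remains negligible after multiplication by $\|\exp(\Psi_0+\Psi_1)\|\le e^{O(wN_v\delta)}$. So we may delete $G_{\rm low}$ from~\eqref{eq:factor}.

All remaining monomials are divisible by $y_0^{m_0}y_1^{m_1}$. The quotient is negligibly close to a probability distribution $G^*$, obtained from exponents satisfying~\eqref{eq:conserve} and~\eqref{eq:box}. Thus, for a negligible $\epsilon$,
\[\big\|F_v-G^*(A_0,A_1,Y_0,Y_1)\,F_0F_1\big\|\le\epsilon\,(1+\|F_0\|\|F_1\|).\]
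By induction over the fewer than $U$ internal nodes, all $\|F_v\|$ are at most $2$, and the series at the root is negligibly close to a monomial times the product of all the $G^*(A_0,A_1,Y_0,Y_1)$.

\paragraph{Each factor consists of moves.} The distribution $G^*(A_0,A_1,Y_0,Y_1)$ throws $i_e$ balls of value $-k$ and $j_e-m_e$ balls of value $1$ into child $e$. Subtract from each of these four counts its smallest possible value. By~\eqref{eq:conserve} and~\eqref{eq:box}, and since $k\sqrt\delta\le\sigma$, what remains is a move at $v$. The subtracted numbers are fixed. They are $O(N_v\delta)$ for value $-k$ and $O(N_v\sigma^2)$ for value $1$, so Lemma~\ref{lem:dense} turns them into moves further down. A node receives $O(1)$ moves from each of its ancestors.
\end{proof}

\subsection{The binomial distribution}
We now write the binomial as a large Poisson variable minus a small correction built from few jump sizes.

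\begin{lemma}\label{lem:binom}
There are an integer $h$, a real $\Gamma\in[\sigma^2/2,\sigma^2]$, real numbers $c_k$ for $1\le k\le\lceil\sqrt\sigma\rceil$, and a probability distribution $Q$ on the nonnegative integers such that:
\begin{enumerate}
\item[(a)] at most $w+2$ of the $c_k$ are nonzero, $|c_k|k^2\le\sigma^{7/4}$, and $Q(y)\approx\exp\sum_kc_k(y^k-1)$;
\item[(b)] for independent $q\sim Q$ and $Z\sim\mathrm{Poisson}(\Gamma)$, the variable $h+Z-q$ is negligibly close to $\mathrm{Bin}(V,\rho)$;
\item[(c)] $\sigma^2/2\le\mu-h\le\sigma^2$, $\mathrm{Var}\,q=\tO(\sigma^{7/4})$, and $\E q$ is negligibly close to $h+\Gamma-\mu$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\Gamma_1=\sigma^{7/4}/2$, $\Gamma=\sigma^2-\Gamma_1$ and $h=\lfloor\mu-\Gamma+\Gamma_1\rfloor$. The function
\[g(\zeta)=V\ln(1-\rho+\rho e^\zeta)-h\zeta-\Gamma(e^\zeta-1)-\Gamma_1(e^{-\zeta}-1)=\sum_rg_r\zeta^r\]
is analytic and $O(\sigma^2)$ for $|\zeta|\le1/2$. Hence $|g_r|=O(2^r\sigma^2)$. By our choices, $g_0=g_2=0$ and $|g_1|\le1$.

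\paragraph{Matching moments.} Let $D=\lceil\sqrt\sigma\rceil$. We seek $b_0,\ldots,b_D$ with $\sum_kb_k(-k)^r=r!\,g_r$ for $0\le r\le w$. Equivalently, every polynomial $p$ of degree at most $w$ should satisfy
\[\sum_kb_kp(k)=\Lambda(p):=\sum_{r\le w}(-1)^rg_r\,p^{(r)}(0).\]
Markov's inequality for polynomials states that $\max|p'|\le(2w^2/D)\max|p|$ on $[0,D]$. If $|p|\le1$ on $\{0,\ldots,D\}$, it follows that $|p|\le2$ on $[0,D]$, and that $|p^{(r)}(0)|\le2(2w^2/D)^r$. So
\[|\Lambda(p)|=\tO(1/D+\sigma^2/D^3)=\tO(\sqrt\sigma).\]
By linear programming duality, there is a solution with $\sum_k|b_k|=\tO(\sqrt\sigma)$, and a basic optimal solution has at most $w+1$ nonzero entries. In particular,
\begin{equation}\label{eq:second}
\sum_k|b_k|k^2=\tO(\sigma^{3/2}).
\end{equation}
Put $c_1=b_1+\Gamma_1$, and $c_k=b_k$ for $k\ge2$.

\paragraph{Positivity.} Let $\tilde Q(y)=\exp\sum_kc_k(y^k-1)$. It is the generating function of $\mathrm{Poisson}(\Gamma_1)$ times $\exp E$, where $E=\sum_kb_k(y^k-1)$. For $|\mathrm{Re}\,\zeta|\le w/\sqrt{\Gamma_1}$ we have $D|\mathrm{Re}\,\zeta|\le1$. So by~\eqref{eq:second}, $E(e^\zeta)$ differs from its linear part by $\tO(\sigma^{-1/4})\Gamma_1|\zeta|^2$, and Lemma~\ref{lem:pos} applies. Let $Q$ be the normalized restriction of $\tilde Q$ to $\Delta\le w$. This gives (a).

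The support of $Q$ lies in an interval of length $2w\sqrt{\Gamma_1}$. Its mean is negligibly close to that of $\tilde Q$, which is $\Gamma_1-g_1=h+\Gamma-\mu$. Also $\mu-h=\sigma^2-\sigma^{7/4}\pm1$. This gives (c).

\paragraph{Approximation.} Compare $(1-\rho+\rho x)^V$ with $x^he^{\Gamma(x-1)}\tilde Q(1/x)$ at $x=e^{i\theta}$. Since $\sum_kb_k=0$, their logarithms differ by $g(i\theta)-\sum_kb_ke^{-ik\theta}$, whose Taylor coefficients vanish up to order $w$. For $|\theta|\le w/\sigma$, this difference is at most
\[O(\sigma^2)(2|\theta|)^{w+1}+\tO(\sqrt\sigma)(D|\theta|)^{w+1}=2^{-\omega(w)}.\]
For $w/\sigma\le|\theta|\le\pi$, by~\eqref{eq:second}, both functions have modulus at most
\[\exp\big(-\sigma^2(1-\cos\theta)+\tO(\sigma^{3/2})\theta^2\big)=e^{-\Omega(w^2)}.\]
By Fourier inversion, each point probability of $h+Z-q$ is negligibly close to that of the binomial. The binomial is supported on at most $U+1$ points, so (b) follows.
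\end{proof}

\subsection{Proof of the main technical lemma}
\begin{proof}[Proof of Lemma~\ref{lem:main}]
The block counts are independent $\mathrm{Bin}(V,\rho)$ variables conditioned on having sum $T$. Since $T$ is the mean and the mode of that sum, the condition has probability at least $1/(U+1)$. By Lemma~\ref{lem:binom}(b), we may replace the variables by $h+Z_b-q_b$ at negligible cost.

Let $m=T-Nh$ and $|q|=\sum_bq_b$. The condition now reads $\sum_bZ_b=m+|q|$. Given it and $q$, the vector $Z$ is obtained by throwing $m+|q|$ balls of value $1$ into the root. The conditional law of $q$ is $Q^N$ reweighted by
\[\beta(q)=\frac{\Pr[\mathrm{Poisson}(N\Gamma)=m+|q|]}{\Pr[\mathrm{Poisson}(N\Gamma)=\lfloor N\Gamma\rfloor]}\le1.\]
Multiplying ratios of consecutive Poisson probabilities gives
\[1-\beta(q)=O\Big(\frac{(m+|q|-N\Gamma)^2+1}{N\Gamma}\Big).\]
By Lemma~\ref{lem:binom}(c), the mean of $m+|q|$ is negligibly close to $N\Gamma$, and its variance is $N\cdot\tO(\sigma^{7/4})$. So $\E[1-\beta(q)]=\tO(\sigma^{-1/4})$, and dropping the reweighting changes the distribution by at most this much.

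Without the reweighting, the generating series of the counts is
\[\prod_bx_b^h\cdot Y^m\prod_bQ(Y/x_b)\ \approx\ \prod_bx_b^h\cdot Y^m\prod_k\exp\Big(c_k\sum_b\big((Y/x_b)^k-1\big)\Big),\]
where $Y=N^{-1}\sum_bx_b$. Here we used Lemma~\ref{lem:binom}(a) and $\|Y/x_b\|=1$. We have $N\sigma^2/2\le m\le N\sigma^2$. Divide $m$ as evenly as possible among the at most $w+2$ indices $k$ with $c_k\ne0$, and apply Lemma~\ref{lem:atom} to each. This gives a fixed vector and $O(w^2)$ independent moves at each node.
\end{proof}

\section{Discussions and Open Problems}
Theorem~\ref{thm:main} leaves $O(\lg U)$ redundant bits. Some of them name a permutation and a hash function from a fixed list, and this cost is inherent in our passage from typical sets to all sets. We do not know whether $\OPT+O(1)$ bits suffice. Theorem~\ref{thm:sample} shows that a super-constant lower bound cannot come from the hardness of sampling the set to within constant error.

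Our preprocessing is an exhaustive search. On the word RAM, the redundancy $O(U^{1-\delta})$ is useful only for fairly dense sets, and it is far from the $n^\epsilon$ known for dictionaries~\cite{HLYZZ25}. An efficiently constructible structure with redundancy $n^\epsilon$ remains open.

Finally, Corollary~\ref{cor:apps}(b) takes $O(\lg|\Sigma|)$ probes. It would be interesting to determine for which alphabets the occurrences of all symbols can be numbered in constant time.

\end{document}
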